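# A spectral set with no periodic spectrum, and the undecidability of spectrality in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ we construct a finite union of rational polytopes in $\mathbb R^d$ that has an orthogonal basis of exponentials, but none with a periodic set of frequencies. We also prove that no algorithm decides whether a finite union of rational polytopes in $\mathbb R^d$ is spectral.

## 1. Introduction

Write $e(t)=e^{2\pi it}$. A bounded measurable set $\Omega\subset\mathbb R^d$ of positive measure is *spectral*, with *spectrum* $\Lambda$, if the functions $e(\lambda\cdot\theta)$, $\lambda\in\Lambda$, form an orthogonal basis of $L^2(\Omega)$. We call $\Lambda$ *periodic* if it has $d$ linearly independent periods.

We consider the spectral counterparts of the periodic tiling conjecture and of the tiling decision problem. Does every bounded spectral set have a periodic spectrum? Is spectrality decidable?

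### Previous results

In dimension one every spectrum is periodic. Bose and Madan [BM] proved this for finite unions of intervals, and Iosevich and Kolountzakis [IK] for all bounded sets. Fu and Song [FS] recently proved rationality of the normalized spectra.

In higher dimensions a particular spectrum can be non-periodic, as happens for the cube. However, a periodic spectrum exists for every spectral convex body, by Lev and Matolcsi [LM] and the Venkov–McMullen theorem. It also exists for every spectral union of lattice cubes (see the remark in §2). To my knowledge, both questions were open in every dimension $d\ge2$.

For translational *tilings*, Greenfeld and Tao proved aperiodicity in high dimension [GT1] and undecidability when the dimension is part of the input [GT2]. OpenAI [O] and Demaine and Langerman [DL] brought these results, respectively, down to dimension three.

The tiling theorems do not answer the spectral questions, because Fuglede's conjectured equivalence of tiling and spectrality fails for $d\ge2$ [T, KM, Z]. Indeed, the tiles in [O, DL] are unions of lattice cubes, and for that class both spectral questions have a positive answer.

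### New results

A *rational polyhedral set* is a finite union of full-dimensional polytopes with rational vertices. We ignore null sets.

**Theorem A.** For every $d\ge3$ there is a spectral rational polyhedral set in $\mathbb R^d$ with no periodic spectrum. For $d=3$, it can be chosen so that all periods of all its spectra lie on one line.

**Theorem B.** For every fixed $d\ge3$, spectrality of rational polyhedral sets in $\mathbb R^d$ is undecidable. More precisely, it is co-r.e.-complete.

The case $d=2$ remains open. Our sets are not claimed to be connected.

Write frequencies as $(x,z,y)\in\mathbb R^2\times\mathbb R\times\mathbb R^{d-3}$. Both theorems follow from the next one.

**Theorem C.** Fix $d\ge3$. From a finite nonempty set $\mathcal W$ of Wang tiles one can compute a rational polyhedral set $\Omega\subset\mathbb R^d$ such that:

1. $\Omega$ is spectral if and only if $\mathcal W$ tiles the plane;
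2. every spectrum of $\Omega$ containing $0$ lies in $\mathbb Z^d$ and has no period $(x,z,0)$ with $x\ne0$.

### Method and credits

The starting point is the slicing principle of Dutkay and Jorgensen [DJ, Lemma 3.7, Proposition 4.1, Corollary 4.2]: the slices of a spectral set may vary freely, provided they share a spectrum. We use this freedom to make each slice impose a constraint on the spectrum. Related layering appears in [KM, GT1].

Section 3 interleaves finitely many slices into one set whose Fourier transform has only prescribed, isolated zeros in a large cube. Section 5 constructs slices whose orthogonality relations encode a Sudoku puzzle. These are the new steps.

The puzzle in §4 and its analysis are a variant of [GT2], which builds on Aanderaa and Lewis. The use of non-constancy conditions follows [O, DL]. The cyclic dependencies and the blocks of two coprime sizes in §5 are inspired by the tiling encoding of [O]. Apart from textbook facts, the proofs of Theorems A–C use only Berger's theorem [B] that Wang tileability is co-r.e.-complete.

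## 2. A counting criterion

Put $\widehat\Omega(\xi)=\int_\Omega e(\xi\cdot\theta)\,d\theta$. Call $\Lambda$ *orthogonal* if $\widehat\Omega$ vanishes on its nonzero differences. Orthogonal sets are uniformly separated, since $\widehat\Omega\neq0$ near $0$.

Let $f=|\widehat\Omega|^2/|\Omega|^2$. Then $\int f=1/|\Omega|$, and $f>0$ a.e. by analyticity. For orthogonal $\Lambda$, Bessel's inequality gives $f*\delta_\Lambda\le1$. Equality at $\xi$ means that $e(\xi\cdot\theta)$ lies in the closed span of the exponentials from $\Lambda$. So $\Lambda$ is a spectrum exactly when equality holds a.e. (cf. [DJ, Lemma 3.1]).

**Lemma 1.**

(a) Let $\Lambda$ be a spectrum, $A$ a bounded measurable set, and $c(\xi)=\#(\Lambda\cap(\xi+A))$. If $c\le|\Omega||A|$ everywhere, then equality holds a.e. In particular, one always has $c\ge|\Omega||A|$ somewhere.

(b) If, for arbitrarily large $m$, the cube $[0,m]^d$ contains an orthogonal set $\Lambda_m$ of at least $|\Omega|m^d$ points, then $\Omega$ is spectral.

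*Proof.* (a) This is the packing argument of [K]. We have $c=1_{-A}*\delta_\Lambda$, so $f*(|\Omega||A|-c)=0$. Now use $f>0$ a.e.

(b) All but $o(m^d)$ points of $\Lambda_m$ are at distance at least $\sqrt m$ from the boundary of the cube. Hence
$$\int_{[0,m]^d}(1-f*\delta_{\Lambda_m})=o(m^d).$$
So for each $k$, some translate $\Lambda^{(k)}$ of some $\Lambda_m$ satisfies $\int_{[-k,k]^d}(1-f*\delta_{\Lambda^{(k)}})<1/k$.

A subsequence converges locally to an orthogonal set $\Lambda$. Since $f\in L^1$ and the sets are uniformly separated, the convolutions converge in $L^1_{\rm loc}$. Thus $f*\delta_\Lambda=1$ a.e. ∎

**Remark.** Suppose $\Omega=A+[0,1]^d$ is spectral, with $A\subset\mathbb Z^d$ finite. By (a), $[0,1)^d$ contains an orthogonal set $\Lambda_0$ of $\#A$ points. The transform of the cube does not vanish on $\Lambda_0-\Lambda_0$, so $\Lambda_0$ is a spectrum of the finite set $A$. By [DJ, Lemma 3.7], $\Lambda_0+\mathbb Z^d$ is a periodic spectrum of $\Omega$. Spectrality of such sets thus reduces to finitely many polynomial equations on a torus, and is decidable by Tarski's theorem.

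## 3. One set from many slices

Fix positive integers $N,K$. Let $\Gamma=\mathbb Z^2\times\mathbb Z/N$ and $\mathbb T=\mathbb R/\mathbb Z$.

Let $S$ be either $\mathbb T^2$ or a strip $\{\theta\in\mathbb T^2:v\cdot\theta\in[0,1/M)\bmod1\}$, with $v\in\mathbb Z^2$ primitive and $M$ a positive integer. Let $E$ be a finite disjoint union of sets $(S+a)\times\{b\}$, with $a$ rational and $b\in N^{-1}\mathbb Z/\mathbb Z$, of total area $K$. We call its Fourier transform
$$T(x,z)=\sum_{(a,b)}\int_{S+a}e(x\cdot\theta+zb)\,d\theta,\qquad(x,z)\in\Gamma,$$
a *test of mass $K$*.

**Proposition 2.** Given tests $T_1,\dots,T_J$ of mass $K$ and integers $d\ge3$, $R\ge1$, one can compute a rational polyhedral set $\Omega\subset\mathbb R^d$ of measure $K/N$ with the following properties.

(a) Let $n=(x,z,y)\in\mathbb Z^d\setminus\{0\}$. Then $\widehat\Omega(n)=0$ in each of these cases: $y\ne0$; all $T_j(x,z)$ vanish; $x=0$ and $N\mid z$.

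(b) Every zero of $\widehat\Omega$ in $B=[-R,R]^d$ lies in $\mathbb Z^d$. If $(x,z,0)$ is such a zero and $|z|<N$, then all $T_j(x,z)$ vanish.

*Proof.* Let $E_j$ be the set defining $T_j$, and put
$$P_j=\big(E_j+[0,1/N)e_3\big)\times\mathbb T^{d-3}\subset\mathbb T^d.$$
Its Fourier coefficients are
$$\widehat P_j(x,z,y)=1_{y=0}\,T_j(x,z)\int_0^{1/N}e(tz)\,dt.$$
Let $Z$ be the finite set of $n\in B\cap\mathbb Z^d$ at which all $\widehat P_j$ vanish. It does not contain $0$. It is computable, since this only requires testing sums of roots of unity for vanishing. To obtain (b), we make $Z$ the exact zero set of $\widehat\Omega$ in $B$.

Each $P_j$ is invariant under the translations $t\omega_j$, $t\in\mathbb R$, for some nonzero $\omega_j\in\mathbb Z^2\times\{0\}$.

**Step 1: a kernel.** For $U\in GL_d(\mathbb Z)$ put $C_U=U[0,1)^d$ and $w_U=1_{C_U}*1_{-C_U}$. If $u_1,\dots,u_d$ are the columns of $U$, then
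$$\widehat w_U(\xi)=\prod_i\Big(\frac{\sin\pi u_i\cdot\xi}{\pi u_i\cdot\xi}\Big)^2.$$
This is nonnegative, equals $1$ at $0$, and vanishes on $\mathbb Z^d\setminus\{0\}$. We choose a finite family $\mathcal U$ of such matrices as follows.

First, for each $i$, include all bases consisting of $e_i$ and one of $e_j$, $e_j+e_i$ for each $j\ne i$. If $\xi_i\notin\mathbb Z$, one of these bases has no integral inner product with $\xi$.

Second, for each $n\in Z$, take a basis $u_1,\dots,u_d$ of $\mathbb Z^d$ with $u_2,\dots,u_d\perp n$. The Hessian of the corresponding $\widehat w_U$ at $n$ is a positive multiple of $u_1u_1^{\mathsf T}$. Include this basis and those obtained by replacing $u_1$ with $u_1+u_i$, $i\ge2$.

Let $w$ be the average of the $w_U$, $U\in\mathcal U$. Then $\widehat w>0$ off $\mathbb Z^d$, and $\widehat w$ has positive definite Hessian at each point of $Z$.

**Step 2: a target function.** Put
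$$G=\frac{N}{JK}\sum_j1_{P_j}*1_{-P_j}\quad\text{on }\mathbb T^d.$$
This is the average of $1_{P_j-b}$ over $j$ and $b\in P_j$. It is therefore an $L^1$-limit of finite averages of rational translates of the $1_{P_j}$. Its Fourier coefficients are nonnegative and summable, and in $B$ they vanish exactly on $Z$.

Regard $G$ as a periodic function on $\mathbb R^d$ and set
$$\Psi(\xi)=\widehat{Gw}(\xi)=\sum_{n\in\mathbb Z^d}\widehat G(n)\,\widehat w(\xi-n).$$
Then $\Psi\ge\widehat G(0)\widehat w$, and $\Psi=\widehat G$ on $\mathbb Z^d$. So $\Psi>0$ on $B\setminus Z$. At a point of $Z$, the smooth nonnegative function $\Psi-\widehat G(0)\widehat w$ vanishes, so $\Psi$ has positive definite Hessian there. Thus $\Psi$ has the following property, which is stable under small $C^2$ perturbations.

> $(*)$ For some rational $\rho>0$, the real part has positive definite Hessian on the closed $\rho$-balls about the points of $Z$, and is positive on $B$ outside the corresponding open balls.

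**Step 3: candidate sets.** A *candidate* is specified by:

- a list $(j_r,b_r,U_r)_{r=1}^m$, with $b_r\in\mathbb T^d$ rational and $U_r\in\mathcal U$;
- an integer $L>R$;
- an integer $d\times d$ matrix $H$ such that every row $h$ of $H$, and of each $U_r^{-1}+H$, satisfies $|h\cdot\omega_j|>R\|\omega_j\|_1$ for all $j$.

Let $\{\cdot\}$ denote the coordinatewise fractional part. Partition $\mathbb T^d$ into the layers
$$D_r=\{\theta:\{LN\theta_3\}\in[(r-1)/m,r/m)\}.$$
Define
$$V_r=(P_{j_r}+b_r)\cap D_r,\qquad \Phi_r(\theta)=U_r\big(\{U_r^{-1}\theta+H\theta\}-\{H\theta\}\big),\qquad \Omega=\bigcup_r\Phi_r(V_r).$$
We have $\Phi_r(\theta)\equiv\theta\pmod{\mathbb Z^d}$. So $\Phi_r$ cuts $[0,1)^d$ into rational polytopes and translates them by integer vectors. Hence $\Omega$ is rational polyhedral, the union is disjoint, and $\widehat\Omega=\sum_r\widehat V_r$ on $\mathbb Z^d$.

For $n=(x,z,y)\in\mathbb Z^d$,
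$$\widehat V_r(n)=1_{y=0}\,e(n\cdot b_r)\,T_{j_r}(x,z)\int_0^{1/N}1_{D_r}(b_r+te_3)\,e(tz)\,dt.\tag{1}$$
This gives the first two cases of (a). If $n=(0,Nk,0)$, periodicity turns (1) into $K\int_0^{1/N}1_{D_r}(te_3)e(Nkt)\,dt$. Summing over $r$ gives $(K/N)1_{k=0}$. So every candidate has measure $K/N$ and satisfies (a).

We claim that every candidate also satisfies
$$\widehat\Omega(n)=0\quad\text{and}\quad\nabla\widehat\Omega(n)=0\qquad(n\in Z).\tag{2}$$
For $n\in Z$, either a factor before the integral in (1) vanishes, or $z=Nk$ with $0<|k|<L$. In the latter case the integrand is $1/N$-periodic, and shifting $t$ by $1/(LN)$ multiplies it by $e(k/L)\ne1$. So the integral vanishes.

Next,
$$\nabla\widehat\Omega(n)=2\pi i\sum_r\int_{V_r}\Phi_r(\theta)e(n\cdot\theta)\,d\theta.$$
Each coordinate of $\Phi_r$ is a linear combination of functions $\{h\cdot\theta\}-\frac12$, with $h$ a row as above. The set $V_r$ is invariant along $\omega=\omega_{j_r}$. As a function of $t$, the sawtooth $\{h\cdot(\theta+t\omega)\}-\frac12$ has only frequencies that are nonzero multiples of $h\cdot\omega$, whereas $|n\cdot\omega|<|h\cdot\omega|$. Averaging over $t\in[0,1]$ shows that each integral is zero. This proves (2).

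By (2) and strict convexity on the balls, a candidate whose transform satisfies $(*)$ has zero set exactly $Z$ in $B$.

**Step 4: some candidate satisfies $(*)$.** Choose a nonsingular integer matrix $H_0$ with no row orthogonal to any $\omega_j$. Take $H=kH_0$, which is allowed for large $k$.

By Weyl's criterion, $(\theta,kH_0\theta)$ equidistributes in $\mathbb T^{2d}$ as $k\to\infty$. So for continuous $\chi$ on $\mathbb R^d$,
$$\int_{V_r}\chi(\Phi_r(\theta))\,d\theta\ \longrightarrow\ \int_{V_r}\int_{\mathbb T^d}\chi\big(U_r\{U_r^{-1}\theta+\eta\}-U_r\{\eta\}\big)\,d\eta\,d\theta=\int_{\mathbb R^d}\chi\,1_{V_r}\,w_{U_r},$$
where $1_{V_r}$ is extended periodically. The limit holds because the integrand is Riemann integrable. The equality holds because, for uniform $(\theta,\eta)\in\mathbb T^{2d}$, the two points being subtracted are independent and uniform in $C_{U_r}$, and their difference is congruent to $\theta$.

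Now let $L\to\infty$, so that $1_{D_r}\to1/m$ weakly. We find that $\frac1m\sum_r1_{P_{j_r}+b_r}w_{U_r}$ is a weak limit of indicators of candidates. Pairing each translate in the finite averages of Step 2 with every $U\in\mathcal U$, we see that $Gw$ is such a limit too.

All candidates lie in one bounded set. Weak convergence therefore gives locally uniform convergence of the Fourier transforms and all their derivatives. So some candidate satisfies $(*)$.

Finally, $(*)$ consists of strict inequalities on compact sets, for computable functions with computable derivative bounds. When it holds, it can be certified on a finite grid. A dovetailed search over candidates, radii and grids therefore terminates. ∎

## 4. A Sudoku puzzle

Let $\ell$ range over $\{53,59\}$, and put $Q=53\cdot59$. Write $\nu_\ell$ for the $\ell$-adic valuation, with $\nu_\ell(0)=\infty$. For $m\neq0$, put $\langle m\rangle_\ell=m/\ell^{\nu_\ell(m)}\bmod\ell$. The alphabet is
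$$\mathcal A=\mathbb Z/Q\times\mathbb F_{53}^\times\times\mathbb F_{59}^\times\times\mathcal W.$$

A word $(r,g_{53},g_{59},t):\{0,\dots,119\}\to\mathcal A$ is *legal* if the following hold.

- The function $r$ is affine, and $g_\ell(n)=r(n)\bmod\ell$ whenever $\ell\nmid r(n)$.
- There are integer affine functions $\varphi_\ell$, not identically zero mod $\ell$, such that $g_\ell(n)=\langle\varphi_\ell(n)\rangle_\ell$ whenever $\nu_\ell(\varphi_\ell(n))\le1$.
- There are tiles $t_{00},t_{10},t_{01}$, with $t_{10}$ fitting to the right of $t_{00}$ and $t_{01}$ fitting above $t_{00}$, such that $t(n)=t_{ij}$ whenever $(i,j)=(\nu_{53}(\varphi_{53}(n)),\nu_{59}(\varphi_{59}(n)))$ is one of these three indices.

Only $\varphi_\ell\bmod\ell^2$ matters, so the legal words are computable.

A *line* is a set $\{(n,x_1n+x_2):0\le n<120\}$, with $x\in\mathbb Z^2$. A *solution* is a map $F:\{0,\dots,119\}\times\mathbb Z\to\mathcal A$ that is legal on every line. If $F$ is a solution, so is $F(n,cm+An+B)$ for all integers $c,A,B$.

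**Proposition 3** (after [GT2]).

(a) If $\mathcal W$ tiles, there is a solution with $r(0,m)=m\bmod Q$.

(b) If $F$ is a solution in which $r(0,\cdot)$ is non-constant both mod $53$ and mod $59$, then $\mathcal W$ tiles, and no column $F(n,\cdot)$ is periodic.

*Proof.* (a) Given a tiling $\Theta:\mathbb Z^2\to\mathcal W$, put
$$F(n,m)=\big(m,\langle m\rangle_{53},\langle m\rangle_{59},\Theta(\nu_{53}(m),\nu_{59}(m))\big)\qquad(m\ne0),$$
and $F(n,0)=(0,1,1,\Theta(0,0))$. On a line with $x\ne0$, let $a_\ell=\min(\nu_\ell(x_1),\nu_\ell(x_2))$. Take $\varphi_\ell=(x_1n+x_2)/\ell^{a_\ell}$ and $t_{ij}=\Theta(a_{53}+i,a_{59}+j)$. For $x=0$, take $\varphi_\ell=1$ and $t_{ij}=\Theta(i,j)$.

(b) **Step 1.** Consider a function $g$ on a rectangle of size at least $4\times4$, with values modulo an odd number. If $g$ is affine along the slopes $0,\pm1$, then it is affine.

Indeed, write $g(n,m)=\alpha_mn+\beta_m$. At interior cells,
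$$g(n-1,m-1)+g(n+1,m+1)=2g(n,m)=g(n+1,m-1)+g(n-1,m+1).$$
Subtracting the two identities gives $\alpha_{m+1}=\alpha_{m-1}$. Adding them, for two consecutive $n$, shows that $\alpha$ and $\beta$ have zero second differences. So $\alpha$ is constant and $\beta$ is affine.

In particular, $r$ is affine on the whole board. By hypothesis, its $m$-coefficient is a unit mod $Q$.

**Step 2.** For every solution there is a nonzero affine function $\psi(n,m)$ mod $\ell$ with $g_\ell=\psi$ wherever $\psi\ne0$.

Fix $\varphi_\ell$ on each line. Call a cell *exceptional* if $\varphi_\ell$ vanishes there mod $\ell$ for one of the three lines of slope $0,\pm1$ through it. The rectangle $[0,52)\times[0,4k)$ has at most $12k+102$ exceptional cells and contains $13k$ disjoint $4\times4$ squares. For large $k$, some square has no exceptional cell. By Step 1, $g_\ell$ equals a nonzero affine function $\psi$ on that square.

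Call a cell *good* if $\psi=0$ or $\psi=g_\ell$ there. A line with four consecutive good cells is entirely good. This is clear if $\psi$ vanishes on the line. Otherwise, two of the four cells have $\psi\ne0$ and $\varphi_\ell\not\equiv0$, which forces $\psi\equiv\varphi_\ell$ on the line.

Hence four consecutive rows are good. Every cell in an adjacent row lies on a line of slope $\pm1$ crossing those four rows. By induction all cells are good.

**Step 3.** Call a solution *$\ell$-normal* if, for some $b\ne0$, we have $g_\ell(n,m)=bm$ whenever $\ell\nmid m$. If some $\psi$ as in Step 2 has nonzero $m$-coefficient, then a shear $F(n,m+An+B)$ is $\ell$-normal. By Step 1 this applies to our $F$, with $\psi=r\bmod\ell$.

We claim it also applies to $F'(n,\ell m)$ whenever $F'$ is $\ell$-normal. Otherwise, Step 2 gives for that solution a function $\psi=an+c$, which is nonzero at some $n_0\in\{0,1\}$. Then the $g_\ell$-component of $F'$ is constant on the three cells $(n_0+\ell k,\ell k)$, $k=0,1,2$.

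These cells lie on the line $m=n-n_0$, on which normality forces $\varphi_\ell(n)\equiv b(n-n_0)\pmod\ell$. The three integers $\varphi_\ell(n_0+\ell k)/\ell$ are therefore distinct mod $\ell$. Two of them are nonzero mod $\ell$, and these equal the corresponding values of $g_\ell$. This contradiction proves the claim.

By induction, for each $k$ there are $A,B$ such that $F(n,\ell^im+An+B)$ is $\ell$-normal for all $0\le i\le k$. This property depends only on $A,B$ mod $\ell^{k+1}$. By the Chinese remainder theorem, we may arrange that all the solutions
$$F_{ij}(n,m)=F(n,53^i59^jm+An+B),\qquad0\le i,j\le k,$$
are normal for both primes.

A column of $F$ with period $53^iP$, where $53\nmid P$, would give a column of $F_{i0}$ with period $P$. This contradicts normality, so no column is periodic.

**Step 4.** In $F_{ij}$, consider a line through a cell with $\gcd(m,Q)=1$. On it, $\varphi_\ell$ is congruent mod $\ell$ to a nonzero multiple of $m$. So all cells of the line with $\gcd(m,Q)=1$ carry the tile $t_{00}$. Any two cells in adjacent columns are collinear, so all such cells of the board carry a single tile $\Theta(i,j)$.

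On the line $m=n$, at least one of $n=53,106$ has valuation pair $(1,0)$. Hence $t_{10}=\Theta(i+1,j)$ if $i<k$. Likewise, $n=59,118$ gives $t_{01}=\Theta(i,j+1)$ if $j<k$. So $\mathcal W$ tiles arbitrarily large squares, and by compactness it tiles the plane. ∎

## 5. Encoding the puzzle by orthogonality

### Channels and labels

We use $122$ *channels*. Channel $i$ has two *index primes* $q_i,q_i'$ and a set of *value primes* with product $h_i$. It also has a direction $v_i\in\mathbb Z^2$ and a coordinate function $s_i$ with $s_i(v_i)=1$. All the primes are distinct.

- **Column channels**, $0\le i<120$. Take $v_i=(1,-i)$ and $s_i(x)=x_1$. There is one value prime $p_{i,a}>q_iq_i'$ for each $a\in\mathcal A$.
- **Two clock channels.** Take $v_i=(0,1)$ and $s_i(x)=x_2$, with $(q_i,q_i',h_i)=(2,3,53)$ and $(5,7,59)$.

Every value prime is a nonnegative integer combination of its two index primes. For each clock, fix a partition $\Pi_\ell$ of $\mathbb Z/\ell$ into blocks of sizes $q_i,q_i'$. For each column $i$ and symbol $a$, fix a partition $\Pi_{i,a}$ of $\mathbb Z/h_i$ into blocks of sizes $q_i,q_i'$, each contained in a coset of the subgroup of order $p_{i,a}$. Put
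$$M_i=q_iq_i'h_i,\quad N_i=q_i^2q_i'^2h_i,\quad N=\prod_iN_i,\quad K=\prod_iq_iq_i',\quad R_0=\max_iM_i\|v_i\|_\infty.$$

A *label* of a channel is a pair consisting of one of its index primes and one of its value primes. A *selection* is a choice of one label $(q_i^*,p_i^*)$ in each channel. It is *legal* if:

- the symbols $a_0,\dots,a_{119}$ defined by $p_i^*=p_{i,a_i}$ form a legal word;
- for each clock, $q_i^*$ is the size of the block of $\Pi_\ell$ containing the $r$-entry of $a_0$, reduced mod $\ell$.

### The tests

Let $\sigma_m(z)=\sum_{j=0}^{m-1}e(jz/m)$. This equals $m$ if $m\mid z$, and $0$ otherwise. We use four kinds of test.

**(T0)** The function $1_{x=0}\,\sigma_K(z)$.

**(T1)** For an index prime $q$ and a value prime $p$ in different channels,
$$1_{x=0}\,\sigma_{K/q}(z)\big(\sigma_q(z)-1+e(z/p)\big).$$

**(T2)** For each illegal selection, with indices mod $122$,
$$1_{x=0}\,\sigma_{K/\prod_iq_i^*}(z)\prod_i\big(\sigma_{q_i^*}(z)-1+e(z/p^*_{i-1})\big).$$

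**(T3)** For each channel, dropping the index $i$ and writing $\tau=s(x)-z\bmod qq'$,
$$1_{x\in\mathbb Zv}\Big(\int_0^{1/M}e(t\,s(x))\,dt\Big)\sigma_{hK/(qq')}(z)\big(\sigma_{q^2}(z)-1+e(\tau/q')\big)\big(\sigma_{q'^2}(z)-1+e(\tau/q)\big).$$

These are tests of mass $K$. By coprimality, each of (T0)–(T2) expands as $1_{x=0}$ times a sum of $K$ distinct characters of $\mathbb Z/N$.

In (T3), the first two factors form the transform of the strip $v\cdot\theta\in[0,1/M)$. The rest expands into $MK$ characters of $\Gamma$. According to which terms containing $\tau$ are used, the strip is shifted so that $v\cdot\theta$ starts at $0$, $1/q$, $1/q'$ or $1/q+1/q'$. These four strips are disjoint, and for each of them the characters of $\mathbb Z/N$ that occur are distinct.

For $\Sigma\subset\Gamma$, write $\Sigma_x=\{z:(x,z)\in\Sigma\}$. Call $\Sigma$ *full* if every $\Sigma_x$ is a complete residue system mod $K$.

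### From tilings to orthogonal sets

**Proposition 4.** If $\mathcal W$ tiles, there is a full $\Sigma$ such that every test vanishes on every nonzero difference of $\Sigma$.

*Proof.* Take $F$ from Proposition 3(a). At $x\in\mathbb Z^2$, use the partition $\Pi_{i,F(i,ix_1+x_2)}$ in column channel $i$, and $\Pi_\ell$ in each clock. In every channel, the partition is unchanged when $x$ moves along $v_i$.

Fix a channel. Identify $\mathbb Z/N_i$ with the triples $(c,c',\eta)$ of residues mod $q^2,q'^2,h$, taking $0\le c<q^2$ and $0\le c'<q'^2$. Enumerate each block $\beta$, once and for all, as $\beta(0),\dots,\beta(|\beta|-1)$, with arguments read mod $|\beta|$.

Put $s=s(x)$ and write $s\bmod h=\beta(t)$, where $0\le t<|\beta|$. Define
$$Y_i(x)=\begin{cases}\{(c,c',\beta(s-c)):\ \lfloor c/q\rfloor=t,\ \lfloor c'/q'\rfloor\equiv s\bmod q'\},&|\beta|=q,\\ \{(c,c',\beta(s-c')):\ \lfloor c'/q'\rfloor=t,\ \lfloor c/q\rfloor\equiv s\bmod q\},&|\beta|=q'.\end{cases}$$
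This is a complete residue system mod $qq'$. Hence $\Sigma_x=\prod_iY_i(x)$ defines a full set, and (T0) vanishes on its nonzero differences. Now let $(\Delta x,\Delta z)$ be a difference of two points of $\Sigma$.

*(T1).* If the test is nonzero, then $\Delta x=0$ and $K/q\mid\Delta z$. So the two components in the channel of $p$ coincide, and $e(\Delta z/p)=1$. The last factor then forces $q\mid\Delta z$. Thus the points coincide.

*(T2).* Suppose the test is nonzero and the points are distinct. Then $\Delta x=0$, every unselected index prime divides $\Delta z$, and $q_i^*\nmid\Delta z$ for some $i$. The $i$-th factor forces $p_{i-1}^*\nmid\Delta z$. So the components in channel $i-1$ differ, and hence $q_{i-1}^*\nmid\Delta z$.

Going round the cycle, in every channel the two components agree modulo the unselected index prime and differ mod $p_i^*$. By the definition of $Y_i(x)$, the block in use therefore has size $q_i^*$. In a column channel, moreover, $p_i^*=p_{i,F(i,ix_1+x_2)}$. Since $F$ is a solution and $r(0,x_2)=x_2$, the selection is legal. This is a contradiction.

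*(T3).* If the test is nonzero, then $\Delta x\in\mathbb Zv$. So the two points use the same partition. They also have the same $\eta=\beta(j)$. By symmetry assume $|\beta|=q$. Both points satisfy
$$s\equiv c+j\pmod q,\qquad s\equiv\lfloor c'/q'\rfloor\pmod{q'},\qquad s\equiv\beta(\lfloor c/q\rfloor)\pmod h.\tag{3}$$
The first congruence gives $q\mid\Delta\tau$, so the last factor of (T3) forces $\Delta c'=0$. The second then gives $q'\mid\Delta\tau$, so the preceding factor forces $\Delta c=0$. Now (3) gives $M\mid\Delta s$, and the integral forces $\Delta s=0$. Thus $\Delta x=0$ and $K\mid\Delta z$, so the points coincide. ∎

### From orthogonal sets to tilings

**Proposition 5.** Let $\Sigma$ be full, and suppose every test vanishes on its nonzero differences with $\|\Delta x\|_\infty\le R_0$. Then $\mathcal W$ tiles, and $\Sigma$ has no period $(x,z)$ with $x\ne0$.

*Proof.* **Step 1: active labels.** Suppose the residues mod $K$ of two points of $\Sigma_x$ differ only at the prime $q$. By (T1), the points agree modulo every value prime outside the channel of $q$. Changing one prime at a time, we obtain functions $\eta_i$ with
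$$z\bmod h_i=\eta_i(x,\,z\bmod q_iq_i')\qquad(z\in\Sigma_x).$$

Call a label $(q,p)$ *active at $x$* if some difference in $\Sigma_x$ is divisible by $K/q$ but not by $p$. Equivalently, $\eta_i(x,k)\bmod p$ can be changed by changing $k$ only at the prime $q$.

Every selection of labels active at $x$ is legal. Indeed, the Chinese remainder theorem combines the witnesses into a single difference $\Delta z$ in $\Sigma_x$. It is divisible by all unselected index primes, and by no $q_i^*$ or $p_i^*$. The expression (T2) is nonzero at $(0,\Delta z)$, so it cannot be one of our tests.

**Step 2: periodicity along a channel.** Fix a channel. A *window* consists of the points $(x,z)\in\Sigma$ with $K/(qq')\mid z$, where $x$ runs through $M$ consecutive points of a line $x_0+\mathbb Zv$. There are $qq'$ such points over each $x$, and $\tau$ takes every value mod $qq'$ once on them.

Take two distinct points of a window with the same $\eta=z\bmod h$. One of the last two factors of (T3) must vanish on their difference. Consequently,
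$$q^2q'^2\nmid\Delta z,\qquad\text{and}\qquad q\mid\Delta\tau\ \text{ or }\ q'\mid\Delta\tau.\tag{4}$$

By the first assertion, the $Mqq'=N_i$ points of a window represent each residue mod $N_i$ exactly once. Comparing consecutive windows gives $\eta_i(x+Mv,\cdot)=\eta_i(x,\cdot)$. So activity in this channel is $Mv$-periodic.

By the second assertion, $\eta_i(x,\cdot)$ is never constant. So at every $x$, every channel has an active label.

**Step 3: both clock labels occur in every window.** Suppose that a clock label $(q,\ell)$ is inactive throughout a window. The argument for $(q',\ell)$ is symmetric.

Then $\eta_i(x,k)$ depends only on $x$ and $k\bmod q'$. So each value $\eta$ is taken at $q$ points that have the same $\tau\bmod q'$ and all possible values of $\tau\bmod q$. Any other point of the window with this $\eta$ differs from one of them in $\tau\bmod q$. By (4), it has the same $\tau\bmod q'$.

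Thus $\tau\bmod q'$ is a function of $\eta$ on the window. Each $\eta$ occurs $q^2q'^2$ times, so the number of points with $q'\mid\tau$ is a multiple of $q^2q'^2$. But that number is $Mq=q^2q'\ell$, a contradiction.

**Step 4: decoding.** Put $D=\prod_{i<120}M_i$ and order $\mathcal A$. Let $a_i(x)$ be the first symbol $a$ such that a label with value prime $p_{i,a}$ is active at $Dx$. By Step 2, it exists and is $v_i$-invariant. Hence $a_i(x)=F(i,ix_1+x_2)$ for some $F$. By Step 1, $F$ is a solution.

The number $D$ is coprime to the period $M$ of each clock. By Steps 2 and 3, each label of that clock is active at some point $(0,Dm)$. By legality, $r(0,m)\bmod\ell$ visits blocks of both sizes, so it is non-constant. Proposition 3(b) now shows that $\mathcal W$ tiles and that no column of $F$ is periodic.

Activity depends only on differences within a slice. So if $(x,z)$ is a period of $\Sigma$, then $x$ is a period of every $a_i$, and $ix_1+x_2$ is a period of column $i$. Taking $i=0,1$ gives $x=0$. ∎

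## 6. Proofs of the theorems

**Proof of Theorem C.** Apply Proposition 2 to the tests of §5, with $R=R_0+N$. We obtain $\Omega$ with $|\Omega|=K/N$.

Suppose $\mathcal W$ tiles. Take $\Sigma$ from Proposition 4. The set
$$\{(x,z,y)\in\mathbb Z^d:(x,z\bmod N)\in\Sigma\}$$
is orthogonal by Proposition 2(a). It has $|\Omega|m^d$ points in $[0,m)^d$ whenever $N\mid m$. By Lemma 1(b), $\Omega$ is spectral.

Conversely, let $\Lambda$ be any spectrum of $\Omega$, translated to contain $0$. Put
$$A=[0,1)^2\times[0,N)\times[0,1)^{d-3}.$$
By Proposition 2(b) and (T0), two distinct points of $\Lambda$ in a translate of $A$ differ by an integer vector $(0,z,0)$ with $K\nmid z$. So each translate contains at most $K=|\Omega||A|$ points. By Lemma 1(a), almost every translate contains exactly $K$.

In particular, the locally finite family of closed boxes $\lambda-\overline A$ covers $\mathbb R^d$. By connectedness, any two points of $\Lambda$ are joined by a chain in $\Lambda$ with steps in $\overline A-\overline A\subset[-R,R]^d$. Proposition 2(b) now gives $\Lambda\subset\mathbb Z^d$.

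It follows that any $N$ consecutive lattice points in direction $e_3$ contain exactly $K$ points of $\Lambda$, with third coordinates distinct mod $K$. Comparing consecutive such segments shows that $\Lambda$ is $Ne_3$-periodic. Therefore
$$\Sigma=\{(x,z\bmod N):(x,z,0)\in\Lambda\}$$
is full. By Proposition 2(b), applied to representatives with $0\le z<N$, it satisfies the hypothesis of Proposition 5. So $\mathcal W$ tiles. A period $(x,z,0)$ of $\Lambda$ gives a period of $\Sigma$, and hence has $x=0$. ∎

**Proof of Theorem A.** Apply Theorem C to a single Wang tile with all edges of one colour. The resulting set is spectral. If a spectrum had $d$ independent periods, its period group would have finite index in $\mathbb Z^d$. It would then contain a nonzero multiple of $e_1$, contradicting Theorem C(2). For $d=3$, that statement places all periods on the third axis. ∎

**Proof of Theorem B.** Hardness follows from Theorem C and Berger's theorem.

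For membership, Lemma 1 shows that $\Omega$ is non-spectral exactly when, for some integer $m\ge1$, the function
$$\sum_{a<b}|\widehat\Omega(\lambda_a-\lambda_b)|^2$$
of $\lceil|\Omega|m^d\rceil$ points $\lambda_a\in[0,m]^d$ has a positive minimum. For rational polyhedral $\Omega$, this can be certified by a finite computation. So non-spectrality is recursively enumerable. ∎
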